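\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lma}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\QSt}{QSt}
\DeclareMathOperator{\val}{val}
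\DeclareMathOperator{\rk}{rank}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[The Conley conjecture in dimension four]{The Conley conjecture for non-uniruled symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed symplectic four-manifold carrying a Hamiltonian diffeomorphism with finitely many periodic points is rational or ruled. This is the Chance-McDuff conjecture in dimension four, in the strong form whose conclusion is uniruledness. In particular, the Conley conjecture holds for all blow-ups of tori, $K3$ surfaces and surfaces of general type, although these have non-zero Gromov-Witten invariants. We assume no non-degeneracy, monotonicity or rationality. The proof combines barcodes and power operations in Floer cohomology with a connection in characteristic $p,$ in the limit of large iterations.
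\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Main results}

Conley conjectured in 1984 that every Hamiltonian diffeomorphism of a torus has infinitely many periodic points. After work of Salamon-Zehnder \cite{SZ92} and Franks-Handel \cite{FH}, this was proved by Hingston \cite{Hingston}, and by Ginzburg \cite{Ginzburg} for all closed symplectically aspherical manifolds. One says that the Conley conjecture holds for a closed symplectic manifold $(M,\om)$ if the same conclusion is true there. It fails for $S^2,$ as an irrational rotation shows. Such failures are expected to be caused by holomorphic spheres (see \cite{GG15, Rezchikov}).

\begin{conj}[Chance-McDuff]\label{conj: CM}
If $(M,\om)$ carries a Hamiltonian diffeomorphism with finitely many periodic points, then it has a non-zero genus zero Gromov-Witten invariant in a non-zero homology class.
\end{conj}

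This says nothing about blow-ups, which always have such invariants. Recall that $(M,\om)$ is \emph{uniruled} if it has such an invariant with a point constraint. The standard maps with finitely many periodic points come from Hamiltonian circle actions, and McDuff \cite{McD09} proved that circle actions force uniruledness. This suggests a stronger statement.

\begin{conj}\label{conj: strong}
If $(M,\om)$ carries a Hamiltonian diffeomorphism with finitely many periodic points, then it is uniruled.
\end{conj}

Earlier work goes in two directions. The first imposes conditions on $[\om]$ and $c_1.$ The Conley conjecture was proved when $c_1$ vanishes on $\pi_2(M)$ by Ginzburg-G\"urel \cite{GG09} and Hein \cite{Hein}, for negative monotone manifolds in \cite{CGG13, GG12}, and, by Ginzburg-G\"urel \cite{GG19}, whenever no $A\in\pi_2(M)$ has both $\om(A)>0$ and $c_1(A)>0.$ The second direction concerns pseudo-rotations, for which the Floer differential vanishes. These were shown to force holomorphic spheres through every point by Shelukhin \cite{Sh21} and \c{C}ineli-Ginzburg-G\"urel \cite{CGG22} in the monotone case, and by Bai-Shelukhin-Wilkins-Xu \cite{BSWX} in general; see also \cite{Rezchikov}. The paper \cite{BSWX}, which also treats maps with the homologically minimal number of fixed points, is the closest to ours.

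We prove Conjecture \ref{conj: strong} in dimension four, with no assumption on the map. All manifolds are connected. A symplectic four-manifold is \emph{rational or ruled} if it is $\C P^2,$ a symplectic $S^2$-bundle over a surface, or a blow-up of one of these. All such manifolds are uniruled.

\begin{thm}\label{thm: main}
Let $(M,\om)$ be a closed symplectic four-manifold which is not rational or ruled. Then every Hamiltonian diffeomorphism of $M$ has infinitely many periodic points.
\end{thm}

A uniruled K\"ahler surface is covered by rational curves, so the following is a special case.

\begin{thm}\label{thm: Kahler}
The Conley conjecture holds for every compact K\"ahler surface of non-negative Kodaira dimension, minimal or not, with any K\"ahler form.
\end{thm}

\begin{rmk}
The criterion of \cite{GG19} applies to no blow-up, since an exceptional class has positive area and Chern number. Nor does it apply to a simply connected manifold on which $c_1$ is not proportional to $[\om],$ such as the elliptic surfaces $E(n),$ $n \geq 3.$ The main point of Theorem \ref{thm: main} is the non-minimal case, which would not follow even from Conjecture \ref{conj: CM}. The hypothesis cannot be dropped, since a generic element of the torus acting on a toric surface has finitely many periodic points.
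\end{rmk}

\begin{rmk}
Our starting point is Shelukhin's proof of a symplectic Hilbert-Smith conjecture \cite{Sh24}. (A proof of the topological conjecture has since appeared in \cite{OpenAI}.) There, power operations show that the spectral norm grows linearly up to an error given by bar lengths, and this error is negligible because there are few long bars and their lengths are bounded. The iterates of a map with finitely many periodic points also have few bars, but the lengths grow linearly. The error then cannot be neglected, and we analyze its algebraic structure instead.
\end{rmk}

Let us describe the method. On the manifolds of Theorem \ref{thm: main}, the $p$-th quantum Steenrod power of the point class is divisible by $u^{2p-2},$ where $u$ is the equivariant parameter. For index reasons, the power of a Floer generator cannot be this divisible. This is the contradiction used for pseudo-rotations in \cite{Sh21, CGG22, BSWX}. In general the divisibility holds only modulo coboundaries. We pass to a limit of large iterations and use the homology of braid groups to show that powers of even coboundaries are divisible by $u^{p-2},$ modulo those coming from shorter bars. A connection shows that, up to a bounded error, only powers of $u^p$ matter. A dimension count then produces a generator whose power is too divisible.

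The connection is a filtered, $\Z/p$-equivariant version of that of Seidel \cite{Sei18}, and its compatibility with power operations is modeled on Seidel-Wilkins \cite{SW}. The link between quantum Steenrod operations and $p$-curvature is due to Lee \cite{Lee}. Its use to obtain regular singularities, through an argument of Katz \cite{Katz}, is due to Chen \cite{Chen}.

We now list the properties of Floer theory that we use, for $M$ as in Theorem \ref{thm: main}. Let $p$ be an odd prime, $G=\Z/p$ and $\F=\F_p.$ Let $\Lambda_0$ be the Novikov ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in\F$ and $0\leq\lambda_i\to\infty,$ and let $\Lambda$ be its field of fractions. By \emph{reduction} we mean discarding all positive powers of $T.$ Put $R=\Lambda_0[q^{\pm1}]$ and $\partial=q\,\frac{\partial}{\partial q}.$ The variables $q,u$ have degree $2,$ and $\theta$ has degree $1.$ Power series are taken in the graded sense, so the homogeneous elements of $R[[u]]$ are $q^mf(y),$ where
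\[ y=u/q,\qquad f\in\Lambda_0[[y]].\]
For a complex $X$ with a $G$-action, $C^*(G;X)=X[[u]]\oplus X[[u]]\theta$ is the usual complex computing group cohomology. Let $QH=H^*(M;\F)\otimes R$ be the quantum cohomology, a sphere in class $A$ having weight $T^{\om(A)}q^{c_1(A)}.$ Let $\mu$ be the point class and $\QSt$ the quantum Steenrod power \cite{SW}.

Write $K_k$ for the $k$-th iterate of a Hamiltonian $K.$ Call $K$ \emph{admissible} if its time-one map has finitely many periodic points, all of them are fixed, no eigenvalue at a fixed point is a root of unity other than $1,$ and no non-contractible orbit has a contractible iterate. From now on only contractible orbits are considered. We grade them by a trivialization of $\det_{\C}TM$ outside a surface $S$ which is dual to $c_1$ and misses the orbits. A capping of an orbit $x$ then corresponds to a multiple $q^mx.$ The grading is normalized to give the Morse index for small autonomous Hamiltonians, and $\Delta(x)$ is the mean index. For admissible $K$ the following hold.

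\begin{enumerate}
\item\label{p: local} (Local cohomology) Over any field, $HF^*_{\loc}(x)$ is supported in degrees $[\Delta(x),\Delta(x)+4].$ We have $\Delta(x^k)=k\Delta(x),$ and $\dim HF^*_{\loc}(x^k)$ does not depend on $k.$

\item\label{p: bars} (Barcodes) The Floer complex has a minimal model $V=V(K).$ It is a finite free complex over $R$ with reduction $\bigoplus_xHF^*_{\loc}(x)[q^{\pm1}],$ and $H(V)\otimes\Lambda\cong QH\otimes\Lambda$ as modules over $QH.$ It has a homogeneous basis consisting of cocycles, the infinite bars, and of pairs $z,b$ with $dz=T^{\beta}b,$ the finite bars, of lengths $\beta>0.$ These lengths are bounded by the Hofer norm and are Lipschitz in the Hofer metric.

\item\label{p: loc} (Localization) The $G$-equivariant Floer complex of $K_p$ has a model $(F,D)$ which is free over $R[[u]]$ on $\bigoplus_xHF^*_{\loc}(x^p)\otimes\langle1,\theta\rangle.$ Multiplication by $\theta$ is given by a chain map, and $F/uF$ is equivalent, up to a shift, to the cone of an endomorphism of $V(K_p).$ There is an $R[[u]]$-linear chain map
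\[\cP:C^*(G;V^{\otimes p})\to F,\]
commuting with $\theta$ up to homotopy. Modulo $T^{\eps},$ for some $\eps>0,$ both $D$ and $\cP$ are sums of local contributions defined over $\F,$ one for each $x.$ Each local $\cP$ is a quasi-isomorphism after inverting $u.$
\end{enumerate}

Put $P(v)=\cP(v^{\otimes p}).$ Fix $0<\beta\leq\infty$ and take all cohomology with coefficients in $\Lambda_0/T^{\beta},$ where $T^\infty=0.$ Then $P$ induces a map $H(V)\to H(F).$ It satisfies $P(\lambda v)=\lambda^pP(v)$ for $\lambda\in R,$ and $uP$ is additive. Let $V'$ be the minimal model for the inverse Hamiltonian. It has the same bar lengths as $V.$

\begin{enumerate}
\setcounter{enumi}{3}
\item\label{p: prod} (Products) $H(V)$ is a module over $QH,$ and there is a $QH$-linear product $H(V')\otimes H(V)\to QH/T^\beta.$ The pairing $\langle v',v\rangle=\int_M v'*v$ is perfect on the reductions. For $b\in QH[[u]]$ there are maps $P_b:H(V)\to H(F),$ linear in $b$ and with the same formal properties as $P=P_1.$ For $v'\in H(V')$ there are $R[[u]]$-linear maps $\Pi_{v'}:H(F)\to (R/T^\beta)[[u]]\langle\theta\rangle.$ For $c\in QH$ they satisfy
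\[ P(c*v)=\pm P_{\QSt(c)}(v),\qquad \Pi_{v'}(P(v))=\pm\int_M\QSt(v'*v).\]

\item\label{p: conn} (Connection) There is a $\Lambda_0$-linear operator $\nabla$ of degree $2$ on $H(F),$ commuting with $u$ and $\theta,$ such that $\nabla q=q(\nabla+u)$ and
\[\nabla P_b(v)=P_{c_1*b}(v)\quad\text{for } b\in H^*(M;\F).\]

\item\label{p: bock} (Bockstein) There is an $R[[u]]$-linear operator $\fb$ on $H(F)$ with $\fb(\theta f)=uf-\theta\,\fb f$ and $u\,\fb P(v)=0.$

\item\label{p: odd} (Odd classes) If $v\in H(V)$ has odd degree, then $P(v)\in u^{(p-3)/2}H(F).$
\end{enumerate}

For \eqref{p: local} see \cite{SZ92, GG10}, for \eqref{p: bars} see \cite{UZ, Sh22}, and for \eqref{p: loc} see \cite{Sei15, ShZ, Sh22} and, on general closed manifolds, \cite{BX, BSWX}. Appendix \ref{app} recalls these constructions and proves \eqref{p: prod}--\eqref{p: odd}. We also use the following result, which extends \cite{GG09, Hein}.

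\begin{thm}[Bai-Shelukhin-Wilkins-Xu \cite{BSWX}]\label{thm: sdm}
Suppose that a Hamiltonian on a closed symplectic $2n$-manifold has an isolated capped one-periodic orbit with mean index $0$ and with non-zero rational local Floer cohomology in degree $2n.$ Then its time-one map has infinitely many periodic points.
\end{thm}

\section{Proof of Theorem \ref{thm: main}}

Let $M$ be as in Theorem \ref{thm: main}. We begin with its holomorphic spheres.

\begin{lma}\label{lma: spheres}
For a generic compatible $J,$ every non-constant $J$-holomorphic sphere covers one of finitely many disjoint exceptional spheres $E_i.$ Let $\fa\subset H^{>0}(M;\F)$ consist of the classes vanishing on all $E_i.$ Then
\[H^*(M;\F)=\F\oplus\fa\oplus\bigoplus_i\F E_i,\qquad c_1=a_0-\sum_iE_i,\quad a_0\in\fa.\]
Quantum multiplication by elements of $\fa$ is classical. With $t_i=T^{\om(E_i)}q$ we have
\[E_i*E_j=0\quad(i\neq j),\qquad E_i*E_i=t_iE_i-\mu.\]
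Finally, for $a\in\fa$ of even degree,
\[\QSt(\mu)=u^{2p-2}\mu,\qquad\int_M\QSt(a)=u^{2p-2}\int_Ma,\qquad\QSt(E_i)=f_iE_i+g_i\mu,\]
where $f_i,g_i\in R[[u]]$ and $f_i$ has reduction $-u^{p-1}.$
\end{lma}

\begin{proof}
A simple sphere for generic $J$ has a class $A$ with $c_1(A)\geq1.$ If $A^2<0,$ it is exceptional by the adjunction inequality. Since $M$ is not rational or ruled, its exceptional classes are pairwise orthogonal \cite{McD92}. Each has a unique $J$-holomorphic representative $E_i,$ and these are disjoint.

Suppose that $A^2\geq0.$ If $b^+>1,$ then $-c_1$ is represented by a possibly empty $J$-holomorphic curve \cite{Taubes}, so $c_1(A)\leq0$ by positivity of intersections. If $b^+=1,$ write $A=A_0-\sum m_iE_i,$ where $A_0$ is a class in the minimal model $(X,\om_X)$ and $m_i=A\cdot E_i\geq0.$ Then $A_0^2\geq0$ and $\om_X(A_0)>0.$ By \cite{Liu}, $c_1(X)^2\geq0$ and $c_1(X)\cdot[\om_X]\leq0.$ The light cone lemma gives $c_1(A_0)\leq0,$ so again $c_1(A)\leq0.$ Thus the case $A^2\geq 0$ does not occur.

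A class in $\fa$ is dual to a cycle missing all $E_i.$ By Gromov compactness, only the zero homology class contributes to counts with this constraint. This gives the statements about $\fa$ and about $\mu\in\fa.$ For the same reason, $E_i*E_i$ and $\QSt(E_i)$ pair trivially with $\fa$ and with $E_j,$ $j\neq i,$ so they lie in the span of $E_i$ and $\mu.$ Likewise $E_i*E_j=0.$ The coefficient $t_i$ comes from the sphere $E_i$ itself, and the reduction of $f_i$ from the classical Steenrod power.
\end{proof}

Suppose now that the time-one map of $H$ has finitely many periodic points. By \cite{Hein}, $c_1$ does not vanish on $\pi_2(M).$ Replacing $H$ by an iterate, we may therefore assume that $H$ is admissible and that every orbit with rational mean index has a capping with mean index $0.$ Let $\nu$ be the number of orbits, and put
\[\eta=\frac1{8\nu},\qquad r=\sum_x\dim HF^*_{\loc}(x;\Q).\]
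Call $k$ \emph{good} if the fractional part of $k\Delta(x)$ exceeds $2\eta$ whenever $\Delta(x)$ is irrational. Since irrational rotations are uniquely ergodic, there is $l_0$ such that every interval of length $l_0$ contains a good integer.

Fix an odd prime $p$ such that
\begin{equation}\label{eq: p} p\eta>r+2\end{equation}
and $\sum_x\dim HF^*_{\loc}(x;\F_p)=r.$ By \eqref{p: local} and universal coefficients, the local cohomology groups of all iterates then have the same dimensions over $\F_p$ and over $\Q,$ in each degree. For $K=H_k,$ the complexes $V$ and $F$ have ranks $r$ and $2r,$ and the number $s$ of finite bars of $V$ does not depend on $k.$

For a finite free complex $X$ over $R,$ let $\ell_X(a)$ be the sum of $\min(a,\beta)$ over the elements of a barcode basis, where $\beta\in[0,\infty]$ is the length of the corresponding bar. This is the length of $H(X/T^a),$ where $R/T^\beta$ has length $\beta.$ The least valuation $\sigma_i$ of an $i\times i$ minor of the differential is the sum of the $i$ shortest finite bar lengths, or $\infty$ if there are fewer than $i$ finite bars. Therefore
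\begin{equation}\label{eq: length}\ell_X(a)=\min_{i\geq 0}\big((\rk X-2i)a+2\sigma_i\big).\end{equation}
The next lemma is a form of the Smith inequality of \cite{Sh22}.

\begin{lma}\label{lma: Smith}
Let $K=H_k,$ and let $\gamma_1\leq\dots\leq\gamma_{2s}$ list each of the numbers $p\beta$ twice, where $\beta$ runs over the finite bar lengths of $V.$ Every $i\times i$ minor of $D$ is divisible by $T^{\gamma_1+\dots+\gamma_i},$ and vanishes if $i>2s.$ Moreover,
\begin{equation}\label{eq: Smith}2p\,\ell_{V(K)}(a)\leq\ell_{F/uF}(pa)\leq2\,\ell_{V(K_p)}(pa).\end{equation}
If $v_1,\dots,v_r$ is a basis of $V,$ then the reductions of $P(v_i),\theta P(v_i)$ form a basis of the reduction of $F[u^{-1}].$
\end{lma}

\begin{proof}
Decompose $V$ into bars and consider the Tate complex $C^*(G;V^{\otimes p})[u^{-1}].$ Tensors involving different bars are permuted freely and contribute a contractible summand. An infinite bar $v$ contributes $v^{\otimes p}$ and $v^{\otimes p}\theta,$ with zero differential. For a finite bar $dz=T^\beta b,$ filter by the number of factors equal to $b.$ The intermediate quotients are free $G$-modules, so the contribution contracts onto the span of $z^{\otimes p},$ $b^{\otimes p}$ and their multiples by $\theta.$ Rescaling $b$ shows that the remaining differential is $T^{p\beta}$ times the one for $\beta=0.$ The latter maps the $z$-part isomorphically onto the $b$-part, because the complex is then acyclic. Thus the Tate complex is equivalent to a free complex $F'$ of rank $2r$ with bar lengths $\gamma_i.$

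By \eqref{p: loc}, the map $F'\to F[u^{-1}]$ induced by $\cP$ is a quasi-isomorphism modulo $T^\eps,$ for small $\eps.$ There it is defined over $\F((u)),$ and the differential of $F'$ vanishes. Since the ranks agree, $D$ vanishes modulo $T^\eps$ and the map is an isomorphism of modules modulo $T^\eps.$ This proves the last assertion. It also shows that the map is an isomorphism of complexes modulo every power of $T,$ which gives the assertion about minors. The first inequality in \eqref{eq: Smith} follows from \eqref{eq: length}, and the second from the long exact sequence of a cone.
\end{proof}

We now pass to the limit. Choose good integers $k_j$ with $0\leq k_j-p^j\leq l_0,$ and a non-principal ultrafilter on the set of indices $j.$ All limits are taken along it. For an element $a=(a_j)$ of the ultrapower of $\Lambda,$ put
\[\val(a)=\lim\frac{\mathrm{ord}_T(a_j)}{k_j}\in[-\infty,\infty].\]
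Then $\cO=\{\val\geq0\}$ is a valuation ring with maximal ideal $\fm=\{\val>0\}.$ Its residue field $\K$ is perfect, since $\Lambda$ is. Sequences in $\Lambda_0[[y]]$ map to $\cO[[y]]$ coefficient by coefficient. After choosing bases, the complexes $V$ and $F$ for $K=H_{k_j}$ therefore define complexes $V_\cO$ over $\cO[q^{\pm1}]$ and $F_\cO$ over $\cO[q^{\pm1}][[u]].$ If $\beta_1(j)\leq\dots\leq\beta_s(j)$ are the finite bar lengths, we call $\lambda_i=\lim\beta_i(j)/k_j$ the \emph{asymptotic lengths}.

\begin{lma}\label{lma: flat}
We have $0<\lambda_i<\infty.$ The complex $F_\cO$ has a basis consisting of cocycles and of $2s$ pairs $z,b$ with $Dz=\tau b$ and $\tau\in\cO.$ The numbers $\val(\tau)$ are the $p\lambda_i,$ each taken twice.
\end{lma}

\begin{proof}
Put $L_k(a)=\ell_{V(H_k)}(ka)/k.$ By \eqref{eq: Smith}, $L_k(a)\leq L_{pk}(a)\leq ra,$ so $L_{p^j}$ increases to a limit $L.$ By the Lipschitz property in \eqref{p: bars}, $L_{k_j}$ and $L_{pk_j}$ also converge to $L.$ For small $a$ we have $L(a)\geq L_1(a)=ra,$ so $\lambda_i>0.$ The bound by the Hofer norm gives $\lambda_i<\infty.$

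After rescaling by $k_j,$ the outer terms of \eqref{eq: Smith} have the same limit, and hence so does the middle term. A function $\sum\min(a,\beta)$ with a given number of terms determines the numbers $\beta.$ So for $i\leq2s,$ some $i\times i$ minor of $D$ has a constant term of valuation $\gamma_1+\dots+\gamma_i+o(k_j).$ By Lemma \ref{lma: Smith}, the ideal of $i\times i$ minors in the local domain $\cO[[y]]$ is therefore generated by $T^{\gamma_1+\dots+\gamma_i}.$ It is zero for $i>2s.$

If $s>0,$ then $T^{-\gamma_1}D$ is a differential with an invertible entry, so we can split off a pair with $Dz=T^{\gamma_1}b.$ The ideal of $i\times i$ minors of the complementary summand is generated by $T^{\gamma_2+\dots+\gamma_{i+1}}.$ We conclude by induction.
\end{proof}

Put
\[\ol V=V_\cO\otimes\K,\qquad N=F_\cO\otimes_{\cO[[y]]}\K[[y]].\]
Take $\beta=\beta_1(j)$ in \eqref{p: prod}--\eqref{p: odd}, or $\beta=\infty$ if $s=0.$ The differentials of $V,$ $V'$ and $F$ vanish modulo $T^\beta.$ So the operations in these properties are given by matrices, with $\nabla-u\partial$ in place of $\nabla,$ and multiplication by $u$ is injective. Since $T^{\beta}\in\fm,$ the operations and the identities between them pass to $\ol V,$ to $N$ and to the corresponding limit $\ol V'$ of $V'.$ In particular $P:\ol V\to N$ is additive, and $\fb P=0.$ Note that each $t_i$ is invertible in $\K[q^{\pm1}].$

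\begin{lma}\label{lma: index}
If $v_1,\dots,v_r$ is a basis of $\ol V,$ then $P(v_i),\theta P(v_i)$ form a basis of $N[u^{-1}].$ If $v\in\ol V$ is homogeneous and non-zero, then
\[P(v)\notin u^{2p-r-2}N.\]
\end{lma}

\begin{proof}
Let $k=k_j.$ Consider a non-zero element $q^m\xi$ of degree $d,$ with $\xi\in HF^*_{\loc}(x^k),$ and put $\Delta=k\Delta(x)+2m.$ We claim that
\[d-\Delta\leq4-2\eta.\]
By \eqref{p: local}, $d-\Delta\leq4.$ If $\Delta(x)$ is irrational, the claim holds because $k$ is good. Otherwise $d-\Delta$ is an integer, and the value $4$ is excluded by Theorem \ref{thm: sdm}, applied to a capping of $x^k$ with mean index $0.$

The local power of $q^m\xi$ has degree $pd.$ It is a combination of terms $u^i\theta^eq^{pm}\xi'$ with $\xi'\in HF^*_{\loc}(x^{pk}),$ and $q^{pm}\xi'$ has degree at least $p\Delta.$ Therefore
\begin{equation}\label{eq: order} i\leq p(d-\Delta)/2\leq2p-p\eta<2p-r-2,\end{equation}
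where the last inequality is \eqref{eq: p}.

By Lemma \ref{lma: Smith} and \eqref{eq: order}, the determinant of the vectors $P(v_i),\theta P(v_i)$ has a non-zero reduction, whose degree in $y$ is bounded independently of $j.$ Along the ultrafilter, one fixed coefficient of this determinant is thus a unit of $\Lambda_0.$ This proves the first assertion.

Up to a scalar in $\K^\times,$ the vector $v$ is represented by a sequence of vectors with non-zero reductions. By Lemma \ref{lma: Smith} their powers have non-zero reductions, in which only exponents satisfying \eqref{eq: order} occur. Again one fixed coefficient is a unit along the ultrafilter, and it remains non-zero in $\K.$
\end{proof}

By \eqref{p: prod} and Lemma \ref{lma: spheres}, $P(\mu*v)=\pm u^{2p-2}P_\mu(v).$ Lemma \ref{lma: index} therefore gives
\begin{equation}\label{eq: point}\mu*v=0,\qquad P_\mu(v)=0\qquad\text{for all }v\in\ol V.\end{equation}
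It follows that the elements $E_i/t_i$ act on $\ol V$ as orthogonal idempotents. Put
\[e=1-\sum_iE_i/t_i.\]
Then $e\ol V$ is the common kernel of the $E_i.$

For $\lambda>0,$ let $B_\lambda\subset\ol V$ be spanned by the targets $b$ of the finite bars of asymptotic length at most $\lambda.$ Equivalently, it is the image of $\{b\in V_\cO\;|\;\tau b\in dV_\cO\},$ where $\val(\tau)=\lambda.$ In particular it is preserved by $QH.$ Define $N_\lambda\subset N$ in the same way, using the pairs of Lemma \ref{lma: flat} with $\val(\tau)\leq p\lambda.$ It is preserved by $\theta.$ We write $B_{<\lambda},N_{<\lambda}$ for the versions with strict inequalities, and $B_\infty,N_\infty$ for the spans of all targets.

\begin{lma}\label{lma: bars}
\leavevmode
\begin{enumerate}
\item[(a)] $N_\lambda[u^{-1}]$ is spanned by $P(B_\lambda)$ and $\theta P(B_\lambda).$
\item[(b)] If $b\in B_\lambda$ has even degree and $\lambda<\infty,$ then $P(b)\in u^{p-2}N+N_{<\lambda}.$
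\item[(c)] There is $m\in\ol V\setminus B_\infty$ of degree $4$ such that $em-m\in B_\infty$ and $P(m)\in u^{2p-2}N+N_\infty.$
\end{enumerate}
\end{lma}

\begin{proof}
Lift a homogeneous $b\in B_\lambda$ to $V_\cO$ so that $\tau b=dz,$ where $\val(\tau)=\lambda.$ The abstract complex over $\F$ with basis $z,dz$ is acyclic, and hence so is the $G$-cochain complex of its $p$-th tensor power. So $(dz)^{\otimes p}$ is the differential of a cochain $Y$ built from tensors in $z$ and $dz.$ Applying $\cP,$ we get
\begin{equation}\label{eq: trans}\tau^pP(b)=D(\cP Y).\end{equation}
Thus $P(B_\lambda)\subset N_\lambda.$ By Lemma \ref{lma: flat}, $\rk N_\lambda=2\rk B_\lambda,$ and (a) follows from Lemma \ref{lma: index}.

For degree reasons, the part of $Y$ involving only $z$ is $c\,u^{(p-1)/2}z^{\otimes p}$ with $c\in\F.$ All other terms contain a factor $dz\in\fm V_\cO.$ So the image of $\cP Y$ in $N$ is $c\,u^{(p-1)/2}P(z).$ If $b$ is even, then $z$ is odd, and by \eqref{p: odd} this image lies in $u^{p-2}N.$

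Let $Dz_i=\tau_ib_i$ be the pairs of Lemma \ref{lma: flat}, and let $\alpha_i$ be the coefficient of $z_i$ in $\cP Y.$ By \eqref{eq: trans}, $P(b)=\sum\tau^{-p}\tau_i\alpha_ib_i.$ In $N,$ the terms with $\val(\tau_i)\geq p\lambda$ are divisible by $u^{p-2},$ and the other terms lie in $N_{<\lambda}.$ This proves (b).

For (c), choose for each $j$ a vector $m_j$ of degree $4$ in the span of the infinite bars, with non-zero reduction, whose class over $\Lambda$ is proportional to $\mu.$ Let $m$ be the limit. Then $m\notin B_\infty.$ Since $E_i*\mu=0,$ the cocycle $E_i*m_j$ lies in the span of the targets of the finite bars. Hence $em-m\in B_\infty.$

Multiplying the unit by a large power of $T,$ we find a class $v\in H(V)$ over $\Lambda_0$ with $\mu*v=T^a[m_j]$ for some $a\geq0.$ By \eqref{p: prod} with $\beta=\infty,$
\[T^{pa}P(m_j)\in u^{2p-2}F+DF.\]
Pass to $F_\cO$ and use the basis of Lemma \ref{lma: flat}. Since $\cO$ is a domain, every coordinate of $P(m)$ other than those along the $b_i$ is divisible by $u^{2p-2}.$
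\end{proof}

The next lemma is where the connection is used. For a homogeneous $f\in\K[q^{\pm1}]((u)),$ let $f^\flat$ be the sum of those monomials of $f$ in which the exponent of $q$ is divisible by $p.$ By Lemma \ref{lma: index}, the formulas
\[\pi(fP(v))=f^\flat P(ev),\qquad\pi(f\theta P(v))=0\]
define an additive map $\pi:N[u^{-1}]\to N[u^{-1}]$ which preserves degrees and commutes with $u.$ The important point is that its pole order is bounded independently of $p.$

\begin{lma}\label{lma: projector}
We have $\pi(N)\subset u^{-r}N.$
\end{lma}

\begin{proof}
We write $\pi$ as a composition of three projections. By \eqref{p: conn}, \eqref{eq: point} and Lemma \ref{lma: spheres},
\[\nabla P(v)=P_{a_0}(v)-\sum_iP_{E_i}(v),\qquad\nabla P_{a_0}(v)=0,\qquad\nabla P_{E_i}(v)=-t_iP_{E_i}(v).\]
The $p$-curvature
\[\Psi=\nabla^p-u^{p-1}\nabla=\prod_{n=0}^{p-1}(\nabla-nu)\]
is a linear endomorphism of $N$ commuting with $\theta.$ Since $(\nabla-nu)t_i^n=t_i^n\nabla,$ we have $\Psi P_{E_i}(v)=-t_i^pP_{E_i}(v).$ Also $\Psi^2$ is a multiple of $\nabla^2,$ and $\nabla^2P(v)$ is a combination of the $P_{E_i}(v).$ Hence
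\[\Psi^2\prod_i(\Psi+t_i^p)=0.\]
As the $t_i$ are invertible, $N=N^0\oplus N^1,$ where $N^0=\ker\Psi^2$ and $N^1=\ker\prod_i(\Psi+t_i^p).$

By \eqref{p: prod}, $P(E_i*v)=\pm f_iP_{E_i}(v).$ This shows that $P((1-e)\ol V)\subset N^1.$ Since $f_i\neq0,$ it also shows that $P_{E_i}(v)=0$ for $v\in e\ol V.$ Thus
\begin{equation}\label{eq: flat}\nabla^2P(v)=0\qquad\text{for }v\in e\ol V,\end{equation}
and $P(e\ol V)\subset N^0.$ Our first projection is $N\to N^0.$ It sends $P(v)$ to $P(ev).$

The second projection is $u^{-1}\fb\theta.$ By \eqref{p: bock} it fixes $P(v),$ and it kills $\theta P(v)$ because $\theta^2=0.$ It sends $N^0$ into $u^{-1}N^0.$

The third is $1-\delta^{p(p-1)},$ where $\delta=u^{-1}\nabla.$ For $v\in e\ol V$ and $f=f^\flat,$ equation \eqref{eq: flat} gives
\[\delta^p(q^nfP(v))=q^nf\,(\delta^p+n)P(v)=n\,q^nfP(v).\]
So the composition of the three projections is $\pi.$ It remains to show that every power of $\delta$ sends $N^0$ into $u^{1-r}N^0.$ We use the saturation argument of G\'erard-Levelt \cite{GL}.

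Let $A_0$ be the part of $N^0$ of a fixed degree, and assume that it is non-zero. It is a free $\K[[y]]$-module of rank at most $r.$ The modules $A_i=A_0+\delta A_0+\dots+\delta^iA_0$ satisfy $A_i\subset y^{-i}A_0.$ Since $(\delta^p-\delta)^2=0$ on $A_0,$ their union $A$ is finitely generated. The operator $\delta$ acts on the space $A/yA,$ which has dimension at most $r.$ The images of the $A_i$ in this space are non-zero and exhaust it, and once two consecutive images agree, all later ones do. Hence $A_{r-1}$ surjects onto $A/yA.$ By Nakayama's lemma, $A=A_{r-1}\subset y^{1-r}A_0.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We keep the assumption that the time-one map of $H$ has finitely many periodic points. Let $W_\lambda$ be the degree $4$ part of $eB_\lambda,$ and put $W=W_\infty\oplus\K\,em,$ with $m$ as in Lemma \ref{lma: bars}. Put $U=P(W)$ and $U_\lambda=P(W_\lambda).$ Since $\K$ is perfect, these are $\K$-vector spaces. By Lemma \ref{lma: index}, a basis of $U$ is linearly independent over $\K((y)).$ Set $w=y^p,$ regard $U((w))$ as a subspace of the degree $4p$ part of $N[u^{-1}],$ and consider the $\K[[w]]$-module
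\[\cL=U((w))\cap u^{-r-2}N.\]
It contains $U[[w]].$ We estimate its size from both sides.

First we claim that
\begin{equation}\label{eq: upper}\cL\subset w^{-2}U[[w]].\end{equation}
Let $v\in W$ and let $v'\in\ol V'$ have degree $0.$ Since $v$ is killed by $\mu$ and by all $E_i,$ so is $v'*v.$ By the multiplication table in Lemma \ref{lma: spheres}, $v'*v$ lies in $\fa\otimes\K[q^{\pm1}].$ So \eqref{p: prod} gives
\[\Pi_{v'}(P(v))=\pm u^{2p-2}\langle v',v\rangle^p.\]
Applying $\Pi_{v'}$ to an element $\sum_iw^iP(v_i)$ of $\cL,$ we find
\[y^{2p-2}\sum_iy^{pi}\langle v',v_i\rangle^p\in y^{-r-2}\K[[y]].\]
The pairing is perfect, so $v_i=0$ unless $pi\geq-2p-r.$ Since $p>r,$ this proves \eqref{eq: upper}.

Next we claim that
\begin{equation}\label{eq: lower}\dim_\K\cL/U[[w]]\geq\dim_\K U+1.\end{equation}
Let $b\in W_\lambda$ with $\lambda<\infty.$ By Lemma \ref{lma: bars}(b) there is $f\in N_{<\lambda}$ of degree $4p$ with $w^{-1}(P(b)-f)\in u^{-2}N.$ By Lemma \ref{lma: bars}(a), $\pi(f)\in U_{<\lambda}((w)).$ Applying $\pi$ and using Lemma \ref{lma: projector}, we obtain an element of $\cL$ congruent to $w^{-1}P(b)$ modulo $U_{<\lambda}((w)).$ In the same way, Lemma \ref{lma: bars}(c) gives an element of $\cL$ congruent to $w^{-2}P(em)$ modulo $U_\infty((w)).$ Now filter $\cL/U[[w]]$ using the subspaces $U_\lambda((w)).$ The quotient at $\lambda$ has dimension at least $\dim U_\lambda/U_{<\lambda},$ and the last quotient has dimension at least $2.$ Adding these up gives \eqref{eq: lower}.

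By \eqref{eq: upper}, $\cL/U[[w]]$ is a subspace of $w^{-2}U\oplus w^{-1}U.$ By \eqref{eq: lower} it meets $w^{-2}U$ non-trivially. So there is a non-zero $v\in W$ with $w^{-2}P(v)\in\cL,$ that is,
\[P(v)\in u^{2p-r-2}N.\]
This contradicts Lemma \ref{lma: index}.
\end{proof}

\section{Outlook}

We have not proved Conjecture \ref{conj: strong} in higher dimensions. Dimension four is used in Lemma \ref{lma: spheres} and, more seriously, in the final count. In dimension $2n$ one expects $w^{-n}$ in place of $w^{-2}$ in \eqref{eq: upper}, while Lemma \ref{lma: bars}(b) still supplies only one power of $w$ for each bar. It seems possible that a version of the power operations in $K$-theory could close this gap. Theorem \ref{thm: main} also does not decide which rational or ruled four-manifolds carry Hamiltonian diffeomorphisms with finitely many periodic points, or whether all those which do admit Hamiltonian circle actions.

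\appendix

\section{The Floer-theoretic operations}\label{app}

\subsection{Counting curves}
Fix $J$ as in Lemma \ref{lma: spheres}, such that the $E_i$ miss the orbits of $K.$ Choose disjoint isolating neighborhoods, or \emph{tubes}, of the graphs of the orbits in $\R/\Z\times M,$ whose projections miss $S$ and the $E_i.$

Each domain below is a punctured sphere $\Sigma$ with a map $t:\Sigma\to\R/\Z,$ and the model equation for $g:\Sigma\to M$ is
\[(dg-X_{K_t}\otimes dt)^{0,1}=0.\]
Its curvature vanishes. At a puncture where $t$ has winding number zero we impose incidence with a Morse half-trajectory. For transversality we replace $K$ by a nearby Hamiltonian whose first and $p$-th iterates are non-degenerate, add small inhomogeneous terms compatible with breaking, and move $S$ slightly. We never change $J.$ Every bubble therefore covers some $E_i$ and has positive Chern number. Unconstrained bubbling has codimension at least two, and the usual transversality, compactness and gluing results apply \cite{FHS, HS}.

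A solution $g$ is counted with weight $T^{E(g)}q^{g\cdot S}.$ Here $E(g)$ is the topological energy for $K$ itself, computed after moving the ends of $g$ to orbits of $K$ inside the tubes. For a compact family of domains there is $\eps>0$ such that, for all sufficiently small perturbations, either $E(g)\geq\eps,$ or $g$ stays in one tube and $E(g)=0.$ Indeed, if the energies and the perturbations tend to zero, then near any sequence of points the solutions subconverge to a solution of zero energy, which follows an orbit of $K.$ See \cite{ShZ, Sh22} for this crossing energy argument. Thus all counts are defined over $\Lambda_0$ and are local modulo $T^\eps.$ The perturbation lemma, applied to contractions of the local complexes onto their cohomology, gives $V.$

\subsection{The equivariant complex and products}
Choose a $G$-invariant Morse-Smale pair on $S^\infty$ with one free orbit of critical points in each index \cite{ShZ}. Couple the Floer equation for $K_p$ to its flow lines, equivariantly for the rotation of $\R/p\Z.$ Since $G$ acts freely on $S^\infty,$ equivariant transversality can be achieved. We choose the perturbations by induction on the index, with sizes having a small sum. This gives a complex $\til C$ with a strict $G$-action, the product over the critical points of copies of the Floer complex of $K_p.$ As $S^\infty$ is contractible, $\til C$ is equivalent to $V(K_p).$ The perturbation lemma turns $C^*(G;\til C)$ into $F.$ Modulo $u$ this complex is the shifted cone of $\sigma-1,$ where $\sigma$ generates $G.$

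Write $C_1,C_0,C_{-1}$ for the Floer complex of $K,$ the Morse complex of $M$ over $R,$ and the Floer complex of the inverse of $K.$ Put $\til C_1=\til C,$ and let $\til C_0$ be the completed tensor product of $C_0$ with the Morse complex of $S^\infty.$ When $l$ and $l+l'$ lie in $\{0,1\},$ the domain
\[\Sigma=\C^*\setminus\{z^p=1\},\qquad 2\pi t=\arg\big(z^{pl}(z^p-1)^{l'}\big),\]
coupled to flow lines in $S^\infty,$ defines a $G$-equivariant chain map $C_{l'}^{\otimes p}\otimes\til C_l\to\til C_{l+l'}.$ Inserting $v^{\otimes p}$ for a cocycle $v$ modulo $T^\beta,$ we get an operator $\Sigma_v$ on equivariant cohomology. For $l=l'=0$ this is the operator of \cite{SW}, and $\Sigma_c(1)=\QSt(c).$ For $l=0$ and $l'=1,$ with the unit inserted at $0,$ the chain map is the equivariant pants product $\cP$ of \cite{Sei15, ShZ}. We define
\[P_b(v)=\Sigma_v(b),\qquad\Pi_{v'}=\int_M\Sigma_{v'}.\]

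Consider the family of domains with one orbit of punctures at $z^p=1$ and another at $z^p=\rho,$ where $1<\rho<\infty.$ As $\rho\to\infty,$ the domain splits into two of the above kind. As $\rho\to1,$ it splits off $p$ pairs of pants, on all of which we use the same non-equivariant data. As in \cite{SW}, this family gives
\[\Sigma_{v'}\Sigma_v=\pm\Sigma_{v'*v}.\]
Evaluating on the unit yields both identities in \eqref{p: prod}. The remaining statements in \eqref{p: prod} are the usual associativity of the pants product and Poincar\'e duality in local Floer cohomology.

\subsection{The connection}
Let $\D$ be the cellular chain complex over $\F,$ in degrees $0,-1,-2,$ of a disc with $p$ vertices and $p$ edges on its boundary $\R/p\Z$ and with one $2$-cell. The group $G$ acts by rotation. For a vertex or an edge $\kappa,$ let $\iota_\kappa$ be the endomorphism of $\til C$ which counts trajectories together with a point of $\R\times\kappa$ mapped to $S.$ To the $2$-cell assign the operator $\partial.$

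The ends of the one-dimensional moduli spaces show that $[d,\iota_\kappa]$ is the operator of the boundary of $\kappa.$ The sum of the edge operators counts each rigid trajectory $g$ with multiplicity $g\cdot S,$ so it equals $\partial d-d\partial.$ With suitable orientations, we have therefore defined a $G$-equivariant $\Lambda_0$-linear chain map
\[\iota:\D\otimes\til C\to\til C\]
of degree $2.$ The augmentation $\D\otimes\til C\to\til C$ is a quasi-isomorphism. On $G$-cohomology, we let $\nabla$ be its inverse followed by $\iota.$ This operator commutes with $H^*(G;\F).$ The commutator of $\iota$ with $q$ is $q$ times the projection onto the $2$-cell. That projection represents the extension
\[0\to\F\to\F[G]\to\F[G]\to\F\to0,\]
whose class is $u,$ after a change of the sign of $u$ if necessary. Hence $\nabla q=q(\nabla+u).$

Let $v$ be a cocycle modulo $T^\beta$ and let $b$ be a Morse cocycle over $\F.$ Write $\cP_b:C_1^{\otimes p}\to\til C$ for the chain map with $b$ inserted at $0.$ Compactify $\C$ by a circle at infinity, and divide it into $p$ sectors by rays from $0$ passing between the roots of unity. Let $\D'$ be the resulting cellular complex. It receives an equivariant quasi-isomorphism from $\D,$ sending the $2$-cell to the sum of the sectors. Define an equivariant map $\Theta:\D'\to\til C$ as follows.
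\begin{itemize}
\item A boundary cell $\kappa$ goes to $\iota_\kappa\cP_b(v^{\otimes p}).$
\item A ray goes to the count defining $\cP_b(v^{\otimes p}),$ with an additional point on the ray mapped to $S.$
\item A sector goes to the analogous count plus $\cP_b(v\otimes\dots\otimes\partial v\otimes\dots\otimes v),$ with $\partial v$ at the input lying in that sector.
\item The center goes to the count in which the additional point has collided with $0,$ so that both constraints lie on a possibly constant sphere attached there.
\end{itemize}

This is a chain map. Indeed, besides ordinary breaking, the additional point can reach the boundary of its cell or, in the case of a sector, escape into the input. The latter end contributes the insertion of $(\partial d-d\partial)v=-d\partial v$ at that input, and this is cancelled by the differential of the extra term.

On the sum of the sectors, the counts give each rigid solution $g$ with multiplicity $g\cdot S.$ By the Leibniz rule, the value of $\Theta$ there is $\partial(\cP_b(v^{\otimes p})).$ So the restriction of $\Theta$ to $\D$ computes $\nabla P_b(v).$ The inclusion of the center into $\D'$ is also an equivariant quasi-isomorphism, so $\nabla P_b(v)$ is the class of the value of $\Theta$ at the center. Inserting at the node a Morse trajectory, whose length varies from $0$ to $\infty,$ identifies this class with $P_{c_1*b}(v).$ This proves \eqref{p: conn}.

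\subsection{The Bockstein operator and odd classes}
All counts are integers, so the Floer complexes and the pants product lift to coefficients in $\Z/p^2.$ Let $\fb$ be the resulting Bockstein operator on the $G$-cohomology of $\til C/T^\beta,$ and normalize $\theta$ by $\fb\theta=u.$ It is $R[[u]]$-linear and satisfies the Leibniz rule. Let $\hat v$ lift a cocycle $v,$ with $d\hat v=pz.$ Then $\hat v^{\otimes p}$ is $G$-invariant, and its differential is $p$ times the norm of $z\otimes\hat v^{\otimes(p-1)}.$ So $\fb[v^{\otimes p}]$ is a transfer from the trivial group, and is killed by $u.$ This proves \eqref{p: bock}.

For \eqref{p: odd}, let $\mathcal C$ be the space of monic polynomials $f$ of degree $p$ with simple roots. It is a classifying space for the braid group on $p$ strands. Each $f$ defines a domain $\C\setminus f^{-1}(0)$ with $2\pi t=\arg f.$ Its ends are parametrized by $f$ near the roots and by $f^{1/p}\sim z$ near infinity. The group $G$ acts by rotating $z.$ It fixes the polynomial $z^p-1,$ which defines $P.$

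Choose a compact $G$-invariant deformation retract of $\mathcal C,$ equivariantly triangulated, with $z^p-1$ as a vertex. Choose perturbation data by induction over its simplices, coupled as before to flow lines in $S^\infty,$ and insert $v$ at all inputs. Since $v$ is odd, permutations act on $v^{\otimes p}$ by their sign. The parametrized counts therefore define a $G$-equivariant chain map
\[C_{-*}(\mathcal C;\F\otimes\mathrm{sign})\to\til C/T^\beta\]
which sends the vertex $z^p-1$ to a representative of $P(v).$

By Cohen's computation \cite{Cohen}, $H_i(\mathcal C;\F_p\otimes\mathrm{sign})$ vanishes unless $i=p-2$ or $i=p-1.$ So we can remove the lower terms of an equivariant cocycle of degree zero one at a time, and the class of the vertex is represented by a cocycle involving only $u^i\theta^e$ with $2i+e\geq p-2.$ This class is thus divisible by $u^{(p-3)/2},$ and so is $P(v).$ \qed

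\end{document}
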